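# Pseudoholomorphic cycles: sharp convergence to the tangent cone and finite measure of the singular set

Claude

*Autonomous unpublished manuscript*

**Abstract.** Bellettini proved that positive-$(p,p)$ integral cycles in a smooth almost complex manifold have unique tangent cones. We show that a Dini condition on $J$ at the point suffices, and that no weaker modulus of continuity does. For smooth $J$ we find the optimal rate of convergence in every dimension. We also prove that the singular set has locally finite $(2p-2)$-dimensional measure.

## 1. Introduction

Let $(M,J)$ be an almost complex manifold of real dimension $2n$. Let $1\le p<n$ and $m=2p$. A *$J$-cycle*, or positive-$(p,p)$ integral cycle, is a locally integral $m$-current $T$ with $\partial T=0$ whose tangent planes are almost everywhere $J$-invariant and carry the complex orientation. A point of $\operatorname{spt}T$ is *regular* if near it $T$ is a multiple of a smooth submanifold. The other points of $\operatorname{spt}T$ form $\operatorname{Sing}T$.

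### Previous results

*Uniqueness.* For smooth $J$, Bellettini [B1] proved that tangent cones are unique at every point. Caniato and Rivière [CR] gave a second proof. The case $p=1$ is in [PR], and [DSS1] extends it to two-dimensional almost minimizers.

*Rates.* For $p=1$, the mass ratio decays like a power of the radius [PR]. Bellettini [B2] obtained an exponent $c/Q$, where $Q$ is the density, and raised the higher-dimensional problem. For $p=1$ and smooth $J$, sharp rates follow from regularity [RT, DSS2] and the normal form of [MW]. In higher dimensions there are rates at special points, such as those whose cone has a smooth link of multiplicity one [S1] and certain flat singular points [MPSS]. For nonintegrable $J$ and $p\ge2$, I know of no explicit exponent valid at every point.

*The singular set.* For smooth $J$, Spolaor [Sp] proved $\dim\operatorname{Sing}T\le m-2$. Minter, Parise, Skorobogatova and Spolaor [MPSS] proved countable $(m-2)$-rectifiability. Local finiteness of $\mathcal H^{m-2}$ was known for integrable $J$ [K], for $p=1$ [RT, DSS2], and for certain intersections of smooth submanifolds [Z].

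### New results

For $\zeta\in\mathbb C^*$, let $T_\zeta$ be the push-forward of $T$ under $x\mapsto x/\zeta$. Let $J_0$ be the standard structure on $\mathbb C^n$, and let $b_m$ be the volume of the unit $m$-ball. A *modulus* is a continuous, concave, increasing function $\varepsilon$ with $\varepsilon(0)=0$. Put
$$E(r)=\int_0^r\frac{\varepsilon(t)}t\,dt+r\int_r^1\frac{\varepsilon(t)}{t^2}\,dt .$$

**Theorem A.** *Let $J$ be a Borel almost complex structure on $B_1\subset\mathbb C^n$ with $|J(x)-J_0|\le\varepsilon(|x|)$, where $\int_0^1\varepsilon(t)\,dt/t<\infty$. Let $T$ be a $J$-cycle with $0\in\operatorname{spt}T$. Then $T_r$ converges as $r\to0$ to a holomorphic cone $\mathbf C$.*

*Let $Q$ be the density of $\mathbf C$ at $0$, and let $q\le Q$ be its largest density away from $0$. There is a constant $K$ such that, for small $r$:*

* **(a)** $\operatorname{dist}_H(\operatorname{spt}T_r\cap\bar B_1,\ \operatorname{spt}\mathbf C\cap\bar B_1)\le K E(r)^{1/q}$;
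* **(b)** $|(T_r-\mathbf C)(\psi)|\le K\|\psi\|_{C^2}E(r)^{\min(1,2/q)}$ *for all $m$-forms $\psi$ supported in $B_1$*;
* **(c)** $\big|\,\|T\|(B_r)/(b_mr^m)-Q\,\big|\le K E(r)^{\min(1,2/q)}$.

*If $J$ is $C^{1,\alpha}$ for some $\alpha>0$, then (a)–(c) hold with $E(r)$ replaced by $r$.*

Applied in normal coordinates, this contains the main theorem of [B1]. Section 5 shows that uniqueness fails for every non-Dini modulus. It also shows that, for smooth $J$, the rate $r^{1/q}$ in (a) is optimal for all $q$, and the rate $r^{2/q}$ in (b) and (c) is optimal for all $q\ge2$. I do not claim that the rates for rough $J$ are optimal.

**Theorem B.** *If $J$ is smooth and $T$ is a $J$-cycle of dimension $2p$, then $\operatorname{Sing}T$ has locally finite $\mathcal H^{2p-2}$-measure.*

Rivière and Tian [RT] conjectured that the singular set of a weakly pseudoholomorphic map has finite measure in codimension four. Caniato [Ca, §1.3] records this as open for projective targets when $n>2$, even for real-analytic $J$. Theorem B supplies the missing step in his reduction.

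**Corollary C.** *Let $J$ be smooth and $n\ge2$. Let $f\in W^{1,2}_{\rm loc}(M,\mathbb{CP}^N)$ be weakly pseudoholomorphic with $d(f^*\omega_{FS})=0$. Then $\operatorname{Sing}f$ has locally finite $\mathcal H^{2n-4}$-measure.*

*Proof.* We use three results of the preprint [Ca], summarized in its §§1.2–1.3.

1. The preimage of almost every hyperplane $H$ defines a $J$-cycle $T_H$ of dimension $2n-2$.
2. For almost every pair, $\operatorname{spt}T_H\cap\operatorname{spt}T_{H'}\subset\operatorname{Sing}(T_H+T_{H'})$.
3. If almost all these intersections have locally finite $\mathcal H^{2n-4}$-measure, then so does $\operatorname{Sing}f$. No uniformity in $(H,H')$ is required.

Apply Theorem B to $T_H+T_{H'}$. ∎

By [Ca], the closedness hypothesis is automatic for real-analytic $J$. Theorems A and B do not depend on [Ca], or on each other.

*Sources of the methods.* Theorem A uses power sums over the fibres of a projection, as in the theory of analytic cycles [K, Ba]. The idea of studying $T_\zeta$ as a function of complex $\zeta$ comes from [BDM]. Theorem B uses a variant of the Lelong–Skoda potential [Sk], restricted to the cycle itself, and an iteration of De Giorgi–Moser type.

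*Conventions.* The symbols $\lesssim$, $\approx$, $O(\cdot)$, $K$, $c$ involve constants that may depend on $T$ and $J$, but not on the scale parameters. A complex structure acts on forms by $(J\sigma)(\xi_1,\dots,\xi_k)=\sigma(J\xi_1,\dots,J\xi_k)$. On functions on $\mathbb C^n$ we put $d^c=-J_0d/4\pi$. Thus $dd^c|x|^2=\omega_0/\pi$, where $\omega_0$ is the standard Kähler form. Let $\Omega_0=\omega_0^p/p!$.

## 2. Mass bounds and compactness

In §§2–4 we assume the hypotheses of Theorem A. The function $E$ is increasing and concave, and $E(r)\ge\varepsilon(r)\gtrsim r$.

The current $T_\zeta$ is a cycle for $J_\zeta(x)=\zeta^{-1}J(\zeta x)\zeta$. The map $\frac12(1-J_0J_\zeta)$ intertwines $J_\zeta$ with $J_0$, and on each fixed ball it is $O(\varepsilon(|\zeta|))$-close to the identity. So on each fixed ball
$$\vec T_\zeta\ \text{ is within } O(\varepsilon(|\zeta|))\text{ of a positively oriented $J_0$-complex plane.}\tag{2.1}$$
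Put $\Theta_0(r)=(b_mr^m)^{-1}\int_{B_r}\langle\Omega_0,\vec T\rangle\,d\|T\|$. This is the mass ratio up to a factor $1+O(\varepsilon(r))$.

**Lemma 2.1.**

1. *The limit $Q=\lim_{r\to0}\Theta_0(r)$ exists, and $\Theta_0(s)\le\Theta_0(r)+K\int_0^r\varepsilon(t)\,dt/t$ for small $s<r$.*
2. *For $x$ in a fixed ball, $s\le1$ and small $\zeta$, we have $\|T_\zeta\|(B_s(x))\lesssim s^{m-1/2}$. If $x\in\operatorname{spt}T_\zeta$, then also $\|T_\zeta\|(B_s(x))\gtrsim s^m$.*
3. *Every sequence $\zeta_k\to0$ has a subsequence along which $T_{\zeta_k}$ converges to a $\mathbb C^*$-invariant positive holomorphic chain of density $Q$ at $0$. The supports converge locally in the Hausdorff sense.*

*Proof.* (1) Lelong's identity uses only Stokes' theorem, so it holds for any cycle. With (2.1) it gives
$$\Theta_0(r)-\Theta_0(s)=\int_{B_r\setminus B_s}\langle(dd^c\log|x|^2)^p,\vec T\rangle\,d\|T\|\ \ge\ -K\int_{B_r\setminus B_s}\frac{\varepsilon(|x|)}{|x|^m}\,d\|T\|.$$
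By dyadic decomposition, the last integral is $\lesssim\sup_{[s,r]}\Theta_0\cdot\int_0^r\varepsilon(t)\,dt/t$. For a small fixed $r$ this term can be absorbed, so $\Theta_0$ is bounded. The stated inequality follows, and it implies that the limit exists.

(2) Let $f(s)=\|T_\zeta\|(B_s(x))$. The form $\Omega_0$ is exact and has comass one. Hence $f(s)$ is at most $1+O(\varepsilon(|\zeta|))$ times the mass of any compactly supported current with the same boundary as the restriction of $T_\zeta$ to $B_s(x)$. Comparison with the cone gives $(m-\frac12)f\le sf'$ almost everywhere. The isoperimetric inequality gives $f\lesssim (f')^{m/(m-1)}$. Integrate both inequalities.

(3) Subsequential limits exist by Federer–Fleming compactness. Testing with multiples of $\Omega_0$ shows that the mass measures converge and that the limit is calibrated by $\Omega_0$. The supports then converge by (2). The limit has constant mass ratio $Q$, so it is a cone. By King's theorem [K], an integral cycle calibrated by $\Omega_0$ is a positive holomorphic chain. An analytic cone is $\mathbb C^*$-invariant. ∎

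## 3. Uniqueness

Let $\pi:\mathbb C^n\to\mathbb C^p$ be a linear surjection, and let $\mathrm{vol}$ be the volume form of $\mathbb C^p$. For a locally integral $m$-current $S$ and almost every $z$, the slice $S^z=\langle S,\pi,z\rangle$ is a locally finite integer combination of Dirac masses. By the area formula, its positive and negative parts satisfy
$$\int (S^z)_\pm(f)\,dz=\int f\,\langle\pi^*\mathrm{vol},\vec S\rangle_\pm\,d\|S\|.\tag{3.1}$$

A *window* consists of $\pi$, a ball $D\subset\mathbb C^p$, and a smooth cutoff $\chi$ that equals $1$ on a ball $B_a(x_0)$ and $0$ outside $B_{2a}(x_0)$. We say that $S$ *fits* the window if
$$\operatorname{spt}S\cap\pi^{-1}(\bar D)\cap\{a\le|x-x_0|\le2a\}=\emptyset .$$
For a holomorphic polynomial $h$ and $\varphi\in C_c^\infty(D)$, put
$$s_h^S(z)=S^z(\chi h),\qquad \Psi=\chi h\,\pi^*(\varphi\,\mathrm{vol}),\qquad F(\zeta)=T_\zeta(\Psi)=\int\varphi\, s_h^{T_\zeta}\,dz .$$
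The function $F$ is smooth and bounded on a punctured disc.

**Lemma 3.1.** *If $T_\zeta$ fits the window, then*
$$|\bar\partial s_h^{T_\zeta}|\lesssim\varepsilon(|\zeta|)\,\pi_\#(\chi\|T_\zeta\|)\quad\text{as measures on }D,\tag{3.2}$$
$$|\bar\zeta\,\partial_{\bar\zeta}F(\zeta)|\lesssim\varepsilon(|\zeta|)\,\|\varphi\|_\infty.\tag{3.3}$$

*Proof.* Let $V$ be a smooth vector field of type $(0,1)$. Since $\partial T_\zeta=0$ and $T_\zeta$ fits, Cartan's formula gives
$$T_\zeta(\mathcal L_V\Psi)=T_\zeta(\Gamma_V),\qquad \Gamma_V=\chi\, i_V\big(dh\wedge\pi^*(\varphi\,\mathrm{vol})\big).$$
The form $\Gamma_V$ has type $(p+1,p-1)$, so it vanishes on complex planes. By (2.1),
$$|T_\zeta(\Gamma_V)|\lesssim\varepsilon(|\zeta|)\int\chi\,|\varphi\circ\pi|\,d\|T_\zeta\|.$$
For (3.2), take a constant $V$ that projects to $\partial/\partial\bar z_j$. For (3.3), take $V=\sum\bar x_j\,\partial/\partial\bar x_j$, for which $\bar\zeta\partial_{\bar\zeta}F=-T_\zeta(\mathcal L_V\Psi)$. ∎

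**Proof of uniqueness.** Let $\mathbf C$ be one tangent cone. The maps $\pi$ with $\ker\pi\cap\operatorname{spt}\mathbf C=\{0\}$ form a nonempty open set. The forms $\pi^*\mathrm{vol}$ span the constant $(p,p)$-forms. They depend polynomially on $(\pi,\bar\pi)$, so they still span when $\pi$ is restricted to any nonempty open set.

Choose finitely many such $\pi_i$ whose forms span. Take $D$ to be the unit ball, $x_0=0$, and $a$ so large that $\mathbf C$ fits each window $(\pi_i,D,\chi)$. Whether $T_\zeta$ fits depends only on $|\zeta|$. Let $\mathsf d$ metrize weak convergence. By Lemma 2.1(3), there is $\eta>0$ such that $T_r$ fits all these windows whenever $r\le\eta$ and $\mathsf d(T_r,\mathbf C)\le\eta$.

Suppose $T_r\not\to\mathbf C$. After decreasing $\eta$, we find $s_k<r_k\to0$ such that
$$T_{r_k}\to\mathbf C,\qquad T_{s_k}\to\mathbf C'\ne\mathbf C,\qquad \mathsf d(T_t,\mathbf C)\le\eta\ \text{ for } t\in[s_k,r_k].$$
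Let $\tilde F(t)$ be the mean of $F$ on $|\zeta|=t$. By (3.3), $|t\tilde F'(t)|\lesssim\varepsilon(t)$ on $[s_k,r_k]$. The Dini condition gives $\tilde F(r_k)-\tilde F(s_k)\to0$. Both cones are rotation invariant, so $\mathbf C(\Psi)=\mathbf C'(\Psi)$ for all $h$, $\varphi$ and $i$.

Thus for almost every $z\in D$, the finitely supported measures $\chi\mathbf C^z$ and $\chi\mathbf C'^z$ agree on all holomorphic polynomials. They are therefore equal. By (3.1), $\mathbf C$ and $\mathbf C'$ agree on all $(p,p)$-forms supported near $0$. Both vanish on forms of other types, so $\mathbf C=\mathbf C'$. This is a contradiction. ∎

By rotation invariance, $T_\zeta\to\mathbf C$ as $\zeta\to0$ in $\mathbb C$.

## 4. Rates of convergence

### 4.1 Recovering points from power sums

**Lemma 4.1.** *Let $a_1,\dots,a_d,b_1,\dots,b_d$ lie in a fixed ball of $\mathbb C^n$. Define their discrepancy $\eta$ as the maximum of $|\sum h(a_j)-\sum h(b_j)|$ over holomorphic monomials $h$ of degree at most $d$. Then:*

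1. *after relabelling, $|a_j-b_j|\lesssim\eta^{1/d}$;*
2. *$|\sum f(a_j)-\sum f(b_j)|\lesssim\|f\|_{C^2}\,\eta^{\min(1,2/d)}$.*

*Proof.* We may assume that $\eta$ is small. For a complex linear form $\lambda$ with $|\lambda|\le1$, put $P_a(t)=\prod(t-\lambda a_j)$, and define $P_b$ likewise. By Newton's identities their coefficients differ by $O(\eta)$.

(1) Consider the union of the discs of radius $K\eta^{1/d}$ about the points $\lambda a_j$. On its boundary, $|P_a|\ge K^d\eta>|P_a-P_b|$ if $K$ is large. Rouché's theorem, applied to each component, gives a labelling with $|\lambda(a_j-b_j)|\lesssim\eta^{1/d}$. A random unit $\lambda$ satisfies $|\lambda(a_i-b_j)|\ge c(n,d)|a_i-b_j|$ for all $i,j$ with positive probability. Use such a $\lambda$.

(2) We use induction on $d$, the case $d=1$ being clear. Normalize $\|f\|_{C^2}=1$. At a cost $O(\eta)$, subtract from $f$ its affine Taylor polynomial at $a_1$. Let $\ell=\operatorname{diam}\{a_j\}$, and let $K$ be a large constant. If $\ell\le K\eta^{1/d}$, then $|f|\lesssim\eta^{2/d}$ at all the points, by (1).

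Otherwise apply the map $x\mapsto(x-a_1)/\ell$. The new discrepancy $\eta'\lesssim\eta/\ell^d$ is small, and the new $f$ has $C^2$ norm $O(\ell^2)$ on $B_2$. Split the $a_j$ into two nonempty groups at distance at least $1/d$. Split the $b_j$ accordingly, using (1).

For all $\lambda$ in some ball of radius $c(n,d)$, the images of the two groups are at distance at least $c(n,d)$. Integrate $t^k(P_a'/P_a-P_b'/P_b)$ over the boundary of the $c/3$-neighbourhood of the first image. This shows that $\sum[(\lambda a_j)^k-(\lambda b_j)^k]$, summed over the first group, is $O(\eta')$ for $k\le d$. This sum is a polynomial in $\lambda$, so its coefficients are $O(\eta')$.

Hence the first group has discrepancy $O(\eta')$, and so does the second. By induction, the quantity in (2) is $\lesssim\ell^2(\eta')^{2/d}\lesssim\eta^{2/d}$. ∎

### 4.2 Convergence of the power sums

Fix $x_0\in\operatorname{spt}\mathbf C\setminus\{0\}$, of density $d\le q$. Choose unitary coordinates $(z,w)\in\mathbb C^p\times\mathbb C^{n-p}$ such that $\{z=0\}$ meets the tangent cone of $\mathbf C$ at $x_0$ only in $0$. Then $x_0$ is isolated in its fibre of the projection $z$ on $\operatorname{spt}\mathbf C$, and the local degree there is $d$ [Ch, §§11, 15].

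Put $\pi_A(z,w)=z-Aw$. Choose a cutoff $\chi$ about $x_0$, a ball $D$ about $\pi_0x_0$, and a small closed ball $\mathcal A$ of matrices about $0$, such that $\mathbf C$ fits $(\pi_A,D,\chi)$ with degree $d$ for all $A\in\mathcal A$. By convergence of supports, $T_\zeta$ fits all these windows for small $\zeta$. By the constancy theorem and weak convergence,
$$T_\zeta^z(\chi)=\mathbf C^z(\chi)=d\quad\text{for a.e. }z\in D .$$
Shrink $\mathcal A$ and choose a ball $U\subset B_a(x_0)$ about $x_0$ with $\pi_A(U)\subset\frac14D$. All estimates below are uniform in $A\in\mathcal A$.

The function $F$ extends continuously to $0$ by $F(0)=\mathbf C(\Psi)$. Let $\|\varphi\|_\infty\le1$. The Cauchy–Pompeiu formula on a fixed small disc, together with (3.3), gives
$$|F(r)-F(0)|\lesssim r+\int|\partial_{\bar\zeta}F|\,\frac{r\,d\mathcal H^2(\zeta)}{|\zeta|\,|\zeta-r|}\lesssim E(r).\tag{4.1}$$
For the last step, split the integral at $|\zeta|=r/2$ and $|\zeta|=2r$.

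Let $\sigma_h=s_h^{T_r}-s_h^{\mathbf C}$. Fix a radial bump function $\varphi_0$ of integral one, supported in a small ball. By (4.1), $|\sigma_h*\varphi_0|\lesssim E(r)$ on $\frac12D$.

Let $G_0$ be the fundamental solution of the Laplacian on $\mathbb C^p$, and let $G=G_0-G_0*\varphi_0$. By the mean value property, $G$ is supported in the same small ball. Also $|\nabla G|\lesssim|z|^{1-m}$, and
$$\sigma_h-\sigma_h*\varphi_0=4\sum_j\partial_{z_j}G*\partial_{\bar z_j}\sigma_h .$$
The function $s_h^{\mathbf C}$ is holomorphic. Let $\eta(z)$ be the maximum of $|\sigma_h(z)|$ over monomials of degree at most $d$. Then (3.2) gives, for almost every $z\in\frac12D$,
$$\eta(z)\lesssim E(r)+\varepsilon(r)\int|z-\pi_Ay|^{1-m}\chi(y)\,d\|T_r\|(y).\tag{4.2}$$

Let $N(z)$ be the mass of the negative part of $\chi T_r^z$. It is an integer. By (4.2), (3.1) and (2.1),
$$\int_{\frac12D}\eta\,dz\lesssim E(r),\qquad\int_DN\,dz\lesssim\varepsilon(r).\tag{4.3}$$
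Where $N(z)=0$, both $\chi T_r^z$ and $\chi\mathbf C^z$ are sums of $d$ Dirac masses, and their discrepancy is $\eta(z)$.

### 4.3 Proof of (b) and (c)

Let $f\in C_c^2(U)$. Where $N\ge1$, we have $|T_r^z(f)-\mathbf C^z(f)|\lesssim N(z)\|f\|_\infty$. Where $N=0$, Lemma 4.1(2) applies. Integrating in $z$ and using (4.3) and Jensen's inequality, we get
$$|(T_r-\mathbf C)(f\,\pi_A^*\mathrm{vol})|\lesssim\|f\|_{C^2}E(r)^{\min(1,2/q)}.$$
The maps $B\pi_A$ with $B\in GL_p(\mathbb C)$ fill an open set, so finitely many of the forms $\pi_A^*\mathrm{vol}$ span the constant $(p,p)$-forms. Forms of other types contribute $O(\varepsilon(r))$. This proves (b) for forms supported in $U$.

A point outside $\operatorname{spt}\mathbf C$ has a neighbourhood that misses both supports for small $r$. A partition of unity therefore gives (b) on any fixed annulus. For a form supported in a fixed ball, decompose dyadically. After rescaling, the piece at $|x|\approx2^{-j}$ has $C^2$ norm $O(2^{-jm}\|\psi\|_{C^2})$. Since $E(2^{-j}r)\le E(r)$, the sum converges. This proves (b) on any fixed ball.

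For (c), Lemma 2.1(1) gives $\Theta_0(r)\ge Q-KE(r)$. Now apply (b) to $\phi(|x|)\Omega_0$, where $\phi$ decreases from $1$ to $0$ on $[1,2]$. It shows that a fixed weighted average of $\Theta_0(tr)$ over $t\in[1,2]$ equals $Q+O(E(r)^{\min(1,2/q)})$. Since $\Theta_0(r)\le\Theta_0(tr)+KE(r)$, (c) follows.

### 4.4 Proof of (a)

Put $\delta=E(r)^{1/q}$. Let $S$ be one of $T_r,\mathbf C$, let $S'$ be the other, and let $x\in\operatorname{spt}S\cap\frac12U$. We claim that $\operatorname{dist}(x,\operatorname{spt}S')\lesssim\delta$.

Choose $A$ uniformly at random in $\mathcal A$. Put $z=\pi_Ax+e$, with $e$ independent and uniform in $B_{2\delta}\subset\mathbb C^p$. For any $y$, with $t=\delta+|x-y|$, we have
$$\mathbb E\,|z-\pi_Ay|^{1-m}\lesssim t^{1-m},\qquad\mathbb P\big(|\pi_A(x-y)|<2\delta\big)\lesssim(\delta/t)^m.\tag{4.4}$$
To see this, write $x-y=(z',w')$, so that $z-\pi_Ay=z'-Aw'+e$. There are three cases.

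* If $|x-y|\le10\delta$, then $e$ has density $O(t^{-m})$.
* If $|x-y|>10\delta$ and $|w'|\ge|x-y|/10$, then $Aw'$ has density $O(t^{-m})$.
* Otherwise, both $|z'-Aw'|$ and $|z-\pi_Ay|$ exceed $|x-y|/2$.

Combine (4.4) with (4.2), (3.1) and the bound $\|T_r\|(B_s(x))\lesssim s^{m-1/2}$. This gives
$$\mathbb E\,\eta\lesssim E(r),\qquad \mathbb E\,N\lesssim\varepsilon(r)\int t^{-m}\chi\,d\|T_r\|\lesssim\varepsilon(r)\,\delta^{-1/2}\lesssim\varepsilon(r)^{1/2}.$$

Let $Y=(S^z)_+(B_\delta(x))$. No complex $p$-plane meets $\ker\pi_A$ nontrivially for all $A\in\mathcal A$. By compactness and (2.1), the average of $\langle\pi_A^*\mathrm{vol},\vec S\rangle_+$ over $A$ is therefore bounded below. By (3.1) and the lower mass bound, $\mathbb E\,Y\ge c>0$. Since $Y\le d+N$,
$$c\le d\,\mathbb P(Y>0,\ N=0)+(d+1)\,\mathbb E\,N .$$
For small $r$, Markov's inequality now yields a pair $(A,z)$ with $Y>0$, $N=0$ and $\eta\lesssim E(r)$. Lemma 4.1(1), applied to this fibre, proves the claim.

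Cover the annulus $\frac12\le|x|\le1$ by finitely many neighbourhoods, and rescale to treat the smaller annuli. Each point of either support in $\bar B_1$ is then within $K\delta$ of the other support. The nearby point can be taken in $\bar B_1$. Indeed, a nearest point to $x$ on a cone has norm at most $|x|$, and a point $x\in\operatorname{spt}\mathbf C$ may first be replaced by $(1-K\delta)x$. This proves (a).

### 4.5 The case $J\in C^{1,\alpha}$

Take $\varepsilon(t)=Kt$, so that $E(r)\approx r\log(1/r)$. The logarithm enters only through (4.1). It is therefore enough to prove $|F(r)-F(0)|\lesssim r$ when $\varphi$ is a translate of $\varphi_0$. By (b), there is $\beta\in(0,\alpha]$ such that, on fixed balls,
$$|(T_\zeta-\mathbf C)(\psi)|\lesssim|\zeta|^\beta\|\psi\|_{C^2}.\tag{4.5}$$

Recall that $\bar\zeta\partial_{\bar\zeta}F=-T_\zeta(\Gamma)$ with $\Gamma$ of type $(p+1,p-1)$. For an endomorphism $B$, let $D_B$ be the derivation on forms given by $D_B\lambda=\lambda\circ B$ on one-forms. Then $D_{J_0}\Gamma=2i\Gamma$. The form $D_{J_\zeta}\Gamma$ vanishes on $J_\zeta$-invariant planes, because $J_\zeta$ has trace zero on them. Hence
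$$T_\zeta(\Gamma)=\tfrac i2\,T_\zeta(D_{J_\zeta-J_0}\Gamma).$$

Write $J(x)=J_0+L'(x)+L''(x)+O(|x|^{1+\alpha})$, with $L'$ complex linear in $x$ and $L''$ antilinear in $x$. Since $J^2=-1$, the values of $L'$ and $L''$ are antilinear endomorphisms. Therefore
$$J_\zeta-J_0=\bar\zeta L'+(\bar\zeta^2/\zeta)L''+O(|\zeta|^{1+\alpha}).$$
For an antilinear $B$, the $(p,p)$-part of $D_B\Gamma$ comes from $B$ acting on the $(1,0)$-factors. So $\mathbf C(D_{aB}\Gamma)=a\,\mathbf C(D_B\Gamma)$ for $a\in\mathbb C$. Using (4.5), we obtain bounded constants $a_1,a_2$ with
$$\partial_{\bar\zeta}F=a_1+a_2\,\bar\zeta/\zeta+O(|\zeta|^\beta).$$
Apply the first inequality of (4.1) to $F-a_1\bar\zeta-a_2\bar\zeta^2/(2\zeta)$, whose $\bar\zeta$-derivative is $O(|\zeta|^\beta)$. It gives $|F(r)-F(0)|\lesssim r$. Theorem A is proved. ∎

## 5. Sharpness

**The Dini condition.** Let $\varepsilon$ be any modulus with $\int_0^1\varepsilon(t)\,dt/t=\infty$. Put
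$$a(t)=\int_t^1\frac{\varepsilon(s)}s\,ds,\qquad f(z)=ze^{ia(|z|)},\qquad \mu=\partial_{\bar z}f=-\frac i2\,\frac{z^2}{|z|^2}\,\varepsilon(|z|)\,e^{ia(|z|)}.$$
Near $0$ we have $|\mu|\le\varepsilon(|z|)$ and $|\nabla\mu|\lesssim\varepsilon(|z|)/|z|$. By concavity, $\mu$ has modulus of continuity $O(\varepsilon)$.

Let $J$ be the structure on $\mathbb C^2$ whose $(1,0)$-forms are spanned by $dz$ and $dw-\mu\,d\bar z$. It has modulus $O(\varepsilon)$, and the Lipschitz graph $w=f(z)$ is a $J$-cycle. As $r\to0$, we have $a(r)\to\infty$, while $a(rt)-a(r)\to0$ for each fixed $t>0$. So every line $w=cz$ with $|c|=1$ is a tangent cone. Products and linear inclusions give examples for all $p<n$.

**The exponent $1/q$.** Let $J=J_0$, and let $\mathbf C$ be the divisor of any homogeneous polynomial $P$ of degree $Q$ on $\mathbb C^{p+1}$. Let $x_0$ be a unit vector of multiplicity $q$, and let $\lambda$ be a linear form with $\lambda(x_0)\ne0$. Take $T=\operatorname{div}(P-\lambda^{Q+1})$. Then $T_r=\operatorname{div}(P-r\lambda^{Q+1})\to\mathbf C$. Points $x\in\operatorname{spt}T_r$ near $x_0$ satisfy
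$$r\lesssim|P(x)|\lesssim|x-x_0|^q.$$
Thus (a) is optimal for every hypersurface cone.

**The exponent $2/q$.** The curve $t\mapsto(t^q,t^{q+1})$ has as tangent cone a line of multiplicity $q$. Its area in $B_r$ is $\pi(qs^{2q}+(q+1)s^{2q+2})$, where $r^2=s^{2q}(1+s^2)$. Its mass ratio therefore exceeds $q$ by $s^2/(1+s^2)\approx r^{2/q}$. By Fubini's theorem, its product with $\mathbb C^{p-1}$ has excess of the same order. So (c) is optimal for $q\ge2$. The same holds for (b), from which (c) was deduced.

## 6. Proof of Theorem B

We construct a function on the cycle that is almost superharmonic and grows at least logarithmically at each singular point. Its Riesz measure then dominates $\mathcal H^{m-2}$ on the singular set. The notation of this section is independent of §§2–5.

### 6.1 Reductions

The statement is local. Choose a smooth Hermitian metric $g$ with fundamental form $\omega$. After a dilation, we work on a neighbourhood of $\bar B_5\subset\mathbb C^n$ on which $g$ is close to the Euclidean metric. It suffices to show $\mathcal H^{m-2}(\operatorname{Sing}T\cap B_{1/2})<\infty$.

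Let $X$ be the regular set. The cycle $T$ is semicalibrated by $\omega^p/p!$, so $\mathcal H^{m-1}(\operatorname{Sing}T)=0$ by [Sp]. The boundary of the multiplicity-one current $[X]$ is a locally flat $(m-1)$-chain supported in this null set. It therefore vanishes [F, 4.1.20]. The cycles $[X]$ and $T$ have the same support and, by the constancy theorem, the same singular set. So we may assume $T=[X]$.

From now on, $\nabla$ and $\Delta$ denote the gradient and Laplacian along $X$ for the metric $g$. Stokes' theorem holds on $X$ and on $X\times X$ for compactly supported smooth ambient forms.

The first variation of $T$ along a vector field $V$ is $T(i_Vd\omega^p)/p!$. Hence $X$ defines an integral varifold with bounded generalized mean curvature. After an isometric embedding in a Euclidean space, we have the following standard facts [S2, §§17, 18, 24].

* *Monotonicity.* If $\Theta(x,r)$ is the mass ratio, then $e^{Kr}\Theta(x,r)$ is nondecreasing for small $r$. In particular, small balls centred on the support have mass $\approx r^m$.
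* *The Michael–Simon inequality.* With $\kappa=m/(m-1)$, we have $\|f\|_{L^\kappa(X)}\lesssim\int_X(|\nabla f|+|f|)$ for $f\in C_c^1(B_3)$.
* *Allard's theorem.* There are small $\delta_0,r_0,c>0$ with the following property. If $x\in\operatorname{spt}T$, $r\le r_0$ and $\Theta(x,r)\le1+\delta_0$, then within distance $cr$ of $x$ the support is a $C^{1,1/2}$ graph with scale-invariant bounds. Here the graph is smooth, by elliptic regularity.

For $x\in X\cap B_3$, define the regularity scale
$$\rho(x)=\sup\{r\le r_0:\ e^{Kr}\Theta(x,r)\le1+\delta_0\}.$$
By Allard's theorem, for $y\in X\setminus\{x\}$,
$$0<\rho(x)\lesssim\operatorname{dist}(x,\operatorname{Sing}T),\tag{6.1}$$
$$|T_yX-T_xX|+\frac{\operatorname{dist}(y-x,T_xX)}{|y-x|}\lesssim\Big(\frac{|y-x|}{\rho(x)}\Big)^{1/2}.\tag{6.2}$$

Choose unitary maps $U(x):(T_xM,J,g)\to\mathbb C^n$ depending smoothly on $x$. For $x\in B_3$ and $r\le1$, put
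$$v(x,y)=U(x)(y-x),\qquad \nu(x,r)=r^{-m}\int_{\{y\in X:\,|v|<r\}}v(x,\cdot)^*(dd^c|v|^2)^p .$$
The set $\{|v(x,\cdot)|<r\}$ lies between balls about $x$ of radii $r(1\pm O(r))$. On it, the integrand is $(1+O(r))/b_m$ times the volume form of $X$. Monotonicity and Allard's theorem therefore give, for $x\in X\cap B_3$,
$$\begin{gathered}-Kr\le\nu(x,r)-1\le K\min\{1,(r/\rho(x))^{1/2}\},\\ \nu(x,r)-1\ge\delta_0-Kr\quad\text{if }r\ge2\rho(x).\end{gathered}\tag{6.3}$$

### 6.2 The potential

Fix a smooth cutoff $\chi_0:[0,\infty)\to[0,1]$ that equals $1$ on $[0,\frac12]$ and $0$ on $[1,\infty)$. For $0<\tau<\frac14$, define on $\mathbb C^n$
$$R=(|v|^2+\tau^2)^{1/2},\qquad\theta=dd^c\log R^2,\qquad k(v)=\int_{|v|}^\infty\frac{2t\,\chi_0(t)}{t^2+\tau^2}\,dt .$$
The form $\theta$ is closed, positive and of type $(1,1)$. The function $k$ is smooth and supported in the closed unit ball. We have $|\theta|\lesssim R^{-2}$ and $|dk|\lesssim R^{-1}$. On $\{|v|\le\frac12\}$ we have $d(J_0dk)=4\pi\theta$.

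For $x\in B_3$, let
$$u_\tau(x)=c_\tau+\int_{y\in X}v(x,\cdot)^*(k\,\theta^p),$$
where the constant $c_\tau$ is chosen below. This is a smooth function on $B_3$.

We have $d^c\log R^2\wedge\theta^{p-1}=R^{-m}d^c|v|^2\wedge(dd^c|v|^2)^{p-1}$. By Stokes' theorem, for almost every $r$ the integral of $v(x,\cdot)^*\theta^p$ over $X\cap\{|v|<r\}$ equals $(r^2/(r^2+\tau^2))^p\,\nu(x,r)$. So we can choose $c_\tau$ such that
$$u_\tau(x)=K_0+\int_0^12\chi_0(r)\Big(\frac{r^2}{r^2+\tau^2}\Big)^{p+1}\big(\nu(x,r)-1\big)\frac{dr}r ,\tag{6.4}$$
with $K_0$ large and independent of $\tau$. By (6.3),
$$u_\tau\approx1+\log\frac1{\rho+\tau}\qquad\text{on }X\cap B_3 .\tag{6.5}$$

The next estimate is the main step. The variation of $J$ produces a bounded error at each dyadic scale above $\rho+\tau$. By (6.5), the number of these scales is controlled by $u_\tau$ itself.

**Proposition 6.1.** *There are measures $\mu_\tau\ge0$ such that, for all $\varphi\in C_c^\infty(B_3)$ and uniformly in $\tau$,*
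$$\Big|\int_X\nabla u_\tau\cdot\nabla\varphi-\int\varphi\,d\mu_\tau\Big|\lesssim\int_Xu_\tau\,(|\varphi|+|\nabla\varphi|).\tag{6.6}$$

*Proof.* **Step 1: linear algebra.** Fix $(x,y)\in X\times X$ with $x\in B_3$ and $0<|v|\le1$. Give $P=T_xX\oplus T_yX$ the complex structure $J=J(x)\oplus J(y)$. Write
$$dv|_P=\Lambda+N,$$
with $\Lambda$ complex linear and $N$ antilinear. We have $dv(\xi,\xi')=U(x)(\xi'-\xi)+O(|v|)$ and $U(x)J(y)=J_0U(x)+O(|v|)$. Therefore
$$|N|\lesssim|v|.$$
Put
$$\gamma=\min\{1,(|v|/\rho(x))^{1/2}\}\ge|v|,\qquad\mathcal E=(\gamma+\tau^2R^{-2})R^{-m}.$$
Summing over dyadic shells and using the upper mass bound and (6.5), we get
$$\int_{\{y\in X:\,|v|\le1\}}\mathcal E\lesssim1+\log\frac1{\rho(x)+\tau}\lesssim u_\tau(x).\tag{6.7}$$

Let $W=U(x)T_xX$, a complex $p$-plane, and let $e=v/|v|$. By (6.2), $e$ lies within $O(\gamma)$ of $W$. So does $\Lambda\xi$ for every unit vector $\xi\in P$. Since $W$ is complex and has real dimension $m$, it follows that for unit vectors $\xi_1,\dots,\xi_m\in P$,
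$$\Lambda\xi_1\wedge\dots\wedge\Lambda\xi_m=e\wedge J_0e\wedge\Xi+O(\gamma),$$
where $\Xi$ is a bounded $(m-2)$-vector.

The eigenvalue of $\theta$ on the line $\mathbb Ce$ is $\tau^2/(\pi R^4)$. So the contractions of $\theta$ with $e$ and $J_0e$ are $O(\tau^2R^{-4})$. Consider the forms
$$\sigma_1=J_0dk\wedge\theta^p,\qquad\sigma_2=\theta^{p+1},$$
which satisfy $|\sigma_j|\lesssim R^{-m-j}$. When $\sigma_j$ is contracted with $e\wedge J_0e$, at least one of these two vectors enters a factor $\theta$. Therefore
$$|\sigma_j(\Lambda\xi_1,\dots,\Lambda\xi_m,\,\cdot\,)|\lesssim R^{-j}\mathcal E,\qquad j=1,2.\tag{6.8}$$

**Step 2: two pointwise estimates.** Let $\omega_x$ be the pull-back of $\omega$ from the first factor. We claim that on $P$
$$J\,v^*(dk\wedge\theta^p)=v^*\sigma_1+O(\mathcal E),\tag{6.9}$$
$$v^*\sigma_2\wedge\omega_x^{p-1}=\Lambda^*\sigma_2\wedge\omega_x^{p-1}+O(\mathcal E).\tag{6.10}$$
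Expand in powers of $N$. In both formulas, the terms of order at least three are $O(|v|^3R^{-m-2})=O(\mathcal E)$.

Since $dv\circ J=J_0(\Lambda-N)$, the difference in (6.9) is $(\Lambda-N)^*\sigma_1-(\Lambda+N)^*\sigma_1$. Only odd orders survive. The first-order terms have $m$ entries from $\Lambda$, so they are $O(\mathcal E)$ by (6.8).

In (6.10), the first-order term is
$$(p+1)\,\Lambda^*\theta^p\wedge\big(\theta(\Lambda\cdot,N\cdot)+\theta(N\cdot,\Lambda\cdot)\big)\wedge\omega_x^{p-1}.$$
This form changes sign under $J$. It has top degree on $P$, and $J$ fixes top-degree forms. So it vanishes. The second-order terms have $m$ entries from $\Lambda$, so they are $O(\mathcal E)$ by (6.8). This proves the claim.

The form $\Lambda^*\sigma_2\wedge\omega_x^{p-1}$ is a product of $2p$ semipositive $(1,1)$-forms on $P$, so it is nonnegative. Define
$$\int\varphi\,d\mu_\tau=\frac{4\pi}{(p-1)!}\int_{(X\times X)\cap\{|v|\le1/2\}}\varphi(x)\,\Lambda^*\sigma_2\wedge\omega_x^{p-1}.$$

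**Step 3: integration by parts.** Write $\equiv$ for equality up to a term bounded by the right side of (6.6). Put $\Phi=\varphi\,\omega^{p-1}$, a form in the variable $x$. We compute $I=\int_Xu_\tau\,d(Jd\Phi)$ in two ways.

First, by Stokes' theorem on $X$,
$$\begin{aligned}I&=-\int_Xdu_\tau\wedge Jd\varphi\wedge\omega^{p-1}+\int_Xu_\tau\,d\big(\varphi\,Jd(\omega^{p-1})\big)\\&\equiv(p-1)!\int_X\nabla u_\tau\cdot\nabla\varphi .\end{aligned}$$

Second, the constant $c_\tau$ contributes nothing to $I$, because $X$ is a cycle. By the theorems of Fubini and Stokes,
$$I=\int_{X\times X}v^*(k\theta^p)\wedge d(Jd\Phi)=-\int_{X\times X}v^*(dk\wedge\theta^p)\wedge Jd\Phi .$$
Apply $J$ to the top-degree integrand and use $J^2d\Phi=-d\Phi$. Then (6.9), (6.7) and Stokes' theorem give
$$I=\int_{X\times X}Jv^*(dk\wedge\theta^p)\wedge d\Phi\equiv\int_{X\times X}v^*\sigma_1\wedge d\Phi=\int_{X\times X}v^*d\sigma_1\wedge\Phi .$$
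On $\{|v|\le\frac12\}$ we have $d\sigma_1=4\pi\sigma_2$. Elsewhere $d\sigma_1$ is bounded uniformly in $\tau$. By (6.10) and (6.7), $I\equiv(p-1)!\int\varphi\,d\mu_\tau$. ∎

### 6.3 Integrability of the potential

**Lemma 6.2.** $\displaystyle\sup_\tau\int_{X\cap B_1}u_\tau<\infty$.

*Proof.* Fix $1/\kappa<b<a<1$. Put $H(t)=(t/(1+t))^a$ and $F(t)=H(t)/t$. Then
$$1-a\le-tF'/F\le1,\qquad 0\le tH'\le H.$$
For $L\ge1$, let $f=u_\tau/L$ and $G=|\nabla f|/f$, and write $H$ for $H(f)$.

Let $\chi\ge0$ be a cutoff supported in $B_2$. Since $u_\tau\gtrsim1$ on $\operatorname{spt}T\cap B_3$, we may use $\varphi=\chi^2F(f)$ in (6.6). Dropping the nonnegative term $\int\varphi\,d\mu_\tau$ gives
$$(1-a)\int_X\chi^2HG^2\lesssim\int_XH\,(\chi^2+\chi|\nabla\chi|)(1+G).$$
By Young's inequality, $\int_X\chi^2HG^2\lesssim\int_XH(\chi^2+|\nabla\chi|^2)$. Since $|\nabla H|\le HG$, the Michael–Simon inequality yields
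$$\|\chi^2H\|_{L^\kappa(X)}\lesssim\int_XH\,(\chi^2+|\nabla\chi|^2),\tag{6.11}$$
uniformly in $L$ and $\tau$.

Fix $D>1$ so large that
$$4D^{-a}\le D^{-b},\qquad4^\kappa\le D^{b(\kappa-1)},\qquad4^\kappa D^{1-b\kappa}<1 .$$
Put $s_j=1+2^{-j}$ and $Y_j=\int_{X\cap B_{s_j}}H\big(u_\tau/(D^jL)\big)$. By (6.11),
$$\mathcal H^m\big(X\cap B_{s_{j+1}}\cap\{u_\tau>D^jL\}\big)\le K(4^jY_j)^\kappa .\tag{6.12}$$
We have $H\le1$ everywhere, and $H(t/D)\le2D^{-a}H(t)$ for $t\le1$. Hence
$$Y_{j+1}\le2D^{-a}Y_j+K(4^jY_j)^\kappa .$$
Choose $\eta>0$ with $K\eta^{\kappa-1}\le D^{-b}/2$. If $Y_0\le\eta$, then $Y_j\le\eta D^{-bj}$ for all $j$, by induction.

By (6.5), $u_\tau\lesssim1+\log(1/\rho)$. This bound is finite on $X$ and independent of $\tau$. By dominated convergence, a single $L$ makes $Y_0\le\eta$ for all $\tau$. Then (6.12) gives
$$\int_{X\cap B_1}u_\tau\lesssim L+L\sum_{j\ge0}D^{j+1}(4^jD^{-bj})^\kappa<\infty .\qquad∎$$

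### 6.4 Conclusion

By (6.3) and (6.4), $u_\tau$ converges pointwise on $X\cap B_3$ as $\tau\to0$. The limit $u$ satisfies $u\approx1+\log(1/\rho)$. By Lemma 6.2 and Fatou's lemma, $u\in L^1(X\cap B_1)$. Since $u_\tau\lesssim u$, the convergence also holds in $L^1(X\cap B_1)$.

For $\varphi\in C_c^2(B_1)$, the function $\Delta\varphi$ is bounded on $X$. The first variation formula gives $\int_X\nabla u_\tau\cdot\nabla\varphi=-\int_Xu_\tau\Delta\varphi$. By (6.6), the measures $\mu_\tau$ are therefore locally uniformly bounded in $B_1$. Let $\mu$ be a subsequential limit. It is a Radon measure on $B_1$, and
$$-\int_Xu\,\Delta\varphi\le\int\varphi\,d\mu+K\int_Xu\,(\varphi+|\nabla\varphi|)\qquad\text{for }0\le\varphi\in C_c^2(B_1).\tag{6.13}$$

Fix $x_0\in\operatorname{Sing}T\cap B_{1/2}$. Let $\varrho$ be the $g$-distance from $x_0$, and let $\mathcal B_r=\{\varrho<r\}$. For small $r$, put
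$$s=\varrho^2/r^2,\qquad\phi(s)=(1-s)_+^3,\qquad\varphi=\phi(s),\qquad A(r)=-r^{-m}\int_Xu\,\phi'(s).$$
We have $\Delta\varrho^2=2m+O(\varrho)$, $|\nabla\varrho|\le1$ and $\phi''\ge0$. Hence
$$\Delta\varphi\le2r^{-2}(m\phi'+2s\phi'')+Kr^{-1}|\phi'|,\qquad\varphi+|\nabla\varphi|\lesssim r^{-1}|\phi'| .$$
Moreover $rA'(r)=r^{-m}\int_Xu\,(m\phi'+2s\phi'')$. So (6.13) gives $-2A'\le r^{1-m}\mu(\mathcal B_r)+KA$, and therefore
$$-(e^{Kr}A)'\lesssim r^{1-m}\mu(\mathcal B_r).$$
Integrating, we obtain
$$\limsup_{r\to0}\frac{A(r)}{\log(1/r)}\lesssim\limsup_{r\to0}\frac{\mu(\mathcal B_r)}{r^{m-2}} .$$

By (6.1), $\rho\lesssim r$ on $X\cap\mathcal B_r$, so $u\gtrsim\log(1/r)$ there. The lower mass bound then gives $A(r)\gtrsim\log(1/r)$. Thus the upper $(m-2)$-density of $\mu$ is at least a fixed $c>0$ at every point of $\operatorname{Sing}T\cap B_{1/2}$. The density comparison theorem [S2, Theorem 3.2] now gives
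$$\mathcal H^{m-2}(\operatorname{Sing}T\cap B_{1/2})\lesssim\mu(B_{3/4})<\infty .$$
This proves Theorem B. ∎
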